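# Biharmonic functions in Lipschitz domains: a dimension-free $L^p$ range and unbounded solutions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain with connected boundary. We use the problems $(D)_p$ and $(R)_p$ for $\Delta^2u=0$ as defined by Kilty and Shen [KS]. They prescribe $u$ and $\nabla u$ on $\partial\Omega$, and require the nontangential maximal function of $\nabla u$, respectively $\nabla^2u$, to lie in $L^p(\partial\Omega)$. By [KS, Theorem 1.1], $(D)_p$ is uniquely solvable if and only if $(R)_{p'}$ is. The main question is for which $p$ this happens.

### Previous results

Both problems are solvable for $p$ near $2$ (Dahlberg–Kenig–Verchota [DKV1], Verchota [V]). The sharp range is known for $d\le7$ (Pipher–Verchota [PV], Shen [S1, S2]). For $d=5,6,7$ it is $2-\varepsilon<p<4+\varepsilon$, and for $d\ge5$ no fixed $p>4$ works in all Lipschitz domains.

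For $d\ge8$, the best result I know is Shen's [S3]:
$$2-\varepsilon<p<p_d+\varepsilon,\qquad p_d=2+\frac4{d-\lambda_d},\qquad \lambda_d=\frac{d+10+2\sqrt{2(d^2-d+2)}}7 .$$
Here $p_8\approx3.70$, $p_9\approx3.42$, $p_{10}\approx3.22$, and $p_d\to2$ as $d\to\infty$. Thus no exponent other than $2$ was known to work in all dimensions.

The sharp result for $d=5,6,7$ comes from boundary Hölder continuity of solutions. To my knowledge, the following three related questions have also been open.

* Are solutions of the clamped biharmonic problem continuous, or even bounded, in high-dimensional Lipschitz domains? Maz'ya and Nazarov [MN] found unbounded solutions for other fourth-order operators.
* Is the $L^p$ Dirichlet problem for the Lamé system solvable for all $2\le p\le\infty$ in Lipschitz domains? Dahlberg and Kenig [DK] proved this for $d=3$. For $d\ge4$, bounded ranges of $p$ are known [S1, DLP].
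* Does Maz'ya's Wiener test for $\Delta^2$, proved for $4\le d\le7$ in [M], hold for $d\ge8$?

This account of the literature relies on [KS] and on memory.

### New results

**Theorem 1.** Let $\Omega\subset\mathbb R^d$, $d\ge5$, be a bounded Lipschitz domain. There is $\varepsilon>0$ such that $(D)_p$ is uniquely solvable for
$$2-\varepsilon<p<\tfrac{10}3+\varepsilon,$$
and $(R)_p$ is uniquely solvable for $\frac{10}7-\varepsilon<p<2+\varepsilon$. One may replace $\frac{10}3$ by $3.9$ if $d=8$, and by $3.7$ if $d=9$.

This enlarges the known range in every dimension $d\ge8$. The key is an estimate that needs no boundary regularity.

**Theorem 2.** Let $\Omega\subset\mathbb R^d$, $d\ge5$, be any bounded open set. Let $u\in H^2_0(\Omega)$ solve $\Delta^2u=\partial_i\partial_jF_{ij}$ in $\Omega$. Then
$$\|\nabla u\|_{L^4}\le C_d\|F\|_{L^{4d/(d+4)}}.$$
For $t>4$ there is no bound on $\|\nabla u\|_{L^t}$ that is uniform over subdomains of the unit ball, even for a fixed smooth $F$.

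The next two theorems give negative answers to the three questions above, in the dimensions stated.

**Theorem 3.** Suppose that either

* (a) $L=\Delta^2$, $m=2$ and $d\ge10$; or
* (b) $L=-\Delta-\kappa\nabla\operatorname{div}$ with $\kappa>0$, $m=1$, and $d\ge d_0(\kappa)$.

Then there are a bounded Lipschitz domain $\Omega\subset\mathbb R^d$ and $f\in C_c^\infty(\Omega)$ such that the solution $u\in H_0^m(\Omega)$ of $Lu=f$ is unbounded. In fact $u\notin L^p(\Omega)$ for large $p$.

In case (b), the weak maximum principle fails in $\Omega$, and the $L^p$ Dirichlet problem is not solvable for large $p$.

**Theorem 4.** For every $d\ge8$ there are a bounded domain $\Omega$ with $0\in\partial\Omega$ and $f\in C_c^\infty(\Omega)$ such that
$$\int_0^1\operatorname{cap}_{H^2}(\overline{B_r}\setminus\Omega)\,r^{3-d}\,dr=\infty,$$
but the solution $u\in H_0^2(\Omega)$ of $\Delta^2u=f$ does not tend to $0$ at the origin.

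I do not decide whether $(D)_4$ is always solvable for $d\ge8$. Theorem 3(a) shows that for $d\ge10$ this cannot be proved through boundedness of solutions.

## 2. A quartic identity

The form $\int\Delta u\,\Delta(u^3)$ has no sign. The main idea is that a nonlocal correction turns it into a sum of nonnegative terms.

In Sections 2–4, functions are real and $d\ge5$. Matrices carry the Hilbert–Schmidt norm. We repeatedly use the identity $\|\nabla^2v\|_2=\|\Delta v\|_2$ on $\mathbb R^d$.

**Lemma 5.** Let $u\in W^{2,\infty}(\mathbb R^d)$ have compact support. Define
$$e=(-\Delta)^{-1}|\nabla u|^2\ge0,\qquad \omega=u^2+4e,\qquad J=\int\Delta u\,\Delta(\omega u),$$
where $(-\Delta)^{-1}$ is the Newtonian potential. Then
$$\boxed{\,J=\int u^2(\Delta u)^2+2\int|u\nabla^2u+\nabla^2e|^2+4\int e\,|\nabla^2u|^2\,}\tag{1}$$
and, with an absolute constant $C$,
$$\int|\nabla u|^4+\int|\nabla^2\omega|^2+\int\omega|\nabla^2u|^2\le CJ.\tag{2}$$

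*Proof.* Under mollification, $u$ and $e$ converge in $W^{2,r}_{\rm loc}$ for every finite $r$, and $\nabla^2e$ converges in $L^2(\mathbb R^d)$. So we may assume $u\in C_c^\infty$.

Put $X=u\nabla^2u$ and $A=\nabla u\otimes\nabla u$. Their traces are $\xi=u\Delta u$ and $\alpha=|\nabla u|^2$, and $|A|=\alpha$. Direct differentiation gives
$$u\Delta^2u=|\nabla^2u|^2-\Delta\alpha+\partial_i\partial_jX_{ij}.$$
Hence, for every smooth $\psi$,
$$\int\Delta u\,\Delta(\psi u)=\int\big(\psi|\nabla^2u|^2-\alpha\Delta\psi+X:\nabla^2\psi\big).\tag{3}$$

Since $\nabla^2(u^2/2)=X+A$, we have $\|X+A\|_2=\|\xi+\alpha\|_2$. Expanding this gives
$$2\int(X:A-\xi\alpha)=\|\xi\|_2^2-\|X\|_2^2.$$
Taking $\psi=u^2$ in (3), we obtain
$$\int\Delta u\,\Delta(u^3)=3\|X\|_2^2-2\|\alpha\|_2^2+2\int(X:A-\xi\alpha)=\|\xi\|_2^2+2\|X\|_2^2-2\|\alpha\|_2^2 .$$
Taking $\psi=e$, we obtain
$$\int\Delta u\,\Delta(eu)=\int e|\nabla^2u|^2+\|\alpha\|_2^2+\int X:\nabla^2e .$$
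Add four times the second formula to the first, and use $\|\alpha\|_2=\|\nabla^2e\|_2$. This proves (1).

For (2), let $\Psi=u^2/2+e$. Then $\Delta\Psi=\xi$ and $A=\nabla^2\Psi-(X+\nabla^2e)$. Therefore
$$\|\alpha\|_2\le\|\xi\|_2+\|X+\nabla^2e\|_2\le(3J/2)^{1/2}.$$
It follows that $\|X\|_2\le\|X+\nabla^2e\|_2+\|\alpha\|_2\le CJ^{1/2}$. Together with (1), this bounds $\int\omega|\nabla^2u|^2$. Finally, $\Delta\omega=2\xi-2\alpha$, which bounds $\|\nabla^2\omega\|_2$. ∎

The formula for $\psi=u^2$ is related to the entropy identities for thin-film equations (Dal Passo–Garcke–Grün). I have not seen (1) elsewhere.

**Proof of Theorem 2.** Put $p=4d/(d+4)$, so that $1/p'=3/4-1/d$.

First let $\Omega$ be smooth and $F\in C_c^\infty(\mathbb R^d)$. Then $u\in C^\infty(\overline\Omega)$, and its extension by zero lies in $W^{2,\infty}$. Since $\omega\in W^{2,r}_{\rm loc}$ for all finite $r$, we have $\omega u\in H_0^2(\Omega)$. Thus
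$$J=\int F:\nabla^2(\omega u).$$
By (2) and Sobolev's inequality,
$$\|\omega\|_{2d/(d-4)}+\|\nabla\omega\|_{2d/(d-2)}\le CJ^{1/2}.$$
Since $|u|\le\omega^{1/2}$, Hölder's inequality gives
$$\|\nabla^2(\omega u)\|_{p'}\le\|\omega^{1/2}\|_{\frac{4d}{d-4}}\big(\|\omega^{1/2}\nabla^2u\|_2+\|\nabla^2\omega\|_2\big)+2\|\nabla\omega\|_{\frac{2d}{d-2}}\|\nabla u\|_4\le CJ^{3/4}.$$
Hence $\|\nabla u\|_4\le CJ^{1/4}\le C\|F\|_p$, with $C$ depending only on $d$.

For general $\Omega$, take smooth open sets $\Omega_j\uparrow\Omega$. The solution in $\Omega_j$ is the orthogonal projection of $u$ onto $H_0^2(\Omega_j)$, so it converges to $u$ in $H^2$. Fatou's lemma gives the estimate. General $F$ follows by density, since $p\ge2$.

For sharpness, let $B$ be the unit ball and $\Sigma$ a linear subspace of codimension $4$. Fix $u\in C_c^\infty(B)$ with $u(0)\neq0$, and set $F=\nabla^2u$. Let $u_\epsilon$ be the solution in $B\cap\{\operatorname{dist}(x,\Sigma)>\epsilon\}$. Since $\Sigma$ has zero $H^2$-capacity, $u_\epsilon\to u$ in $H^2$. For $t>4$, the trace on $\Sigma$ is continuous on $W^{1,t}$. A uniform bound on $\|\nabla u_\epsilon\|_t$ would therefore force $u|_\Sigma=0$, a contradiction. ∎

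The energy estimate gives $\|\nabla u\|_{2d/(d-2)}\le C\|F\|_2$. Interpolating with Theorem 2 yields
$$\|\nabla u\|_{p^*}\le C\|F\|_p\qquad\text{for }2\le p\le\frac{4d}{d+4},\quad p^*=\frac{dp}{d-p}.\tag{4}$$

## 3. The boundary estimate

Let $\Omega$ be Lipschitz, and write $\delta(x)=\operatorname{dist}(x,\partial\Omega)$. We work in small balls $B$ in which $\Omega$ is given by $x_d>\varphi(x')$ with $\|\nabla\varphi\|_\infty\le M$.

Call $u$ *clamped in $B$* if $u\in H^2_{\rm loc}(B)$, $u=0$ a.e. in $B\setminus\Omega$, and $\Delta^2u=0$ in $B\cap\Omega$. For $\chi\in C_c^\infty(B)$, translating upward and mollifying shows that $\chi u\in H_0^2(B\cap\Omega)$. Moreover,
$$\Delta^2(\chi u)=[\Delta^2,\chi]u\quad\text{in }B\cap\Omega,\tag{5}$$
and the commutator is a differential operator of order three.

**Proposition 6.** There is $q=q(d,M)>10/3$ such that, if $P\in\partial\Omega$ and $u$ is clamped in $B(P,2r)$, then
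$$r^{1-d}\int_{\Omega\cap B(P,r)}\frac{|\nabla u|^q}{\delta}\le C\Big(r^{-d}\int_{B(P,2r)}|\nabla u|^2\Big)^{q/2}.\tag{6}$$
One can take $q>3.9$ if $d=8$, and $q>3.7$ if $d=9$.

*Proof.* Normalize so that $P=0$, $r=1$ and $\|\nabla u\|_{L^2(B_2)}=1$. Since $u$ vanishes on a fixed portion of $B_2$, we have $\|u\|_{H^1(B_2)}\le C$. Testing (5) with $\chi u$ gives $\|u\|_{H^2(B_{7/4})}\le C$.

*Step 1: integrability above $4$.* Suppose $u\in W^{1,p}$ near $\operatorname{supp}\chi$. Then $[\Delta^2,\chi]u\in W^{-2,p}(B_2)$, so it equals $\partial_i\partial_jF_{ij}$ with a corresponding bound on $\|F\|_p$. For $p$ in the range of (4), we conclude that $\chi u\in W^{1,p^*}$. Starting from $p=2$ and using finitely many nested cutoffs, we reach $\|\nabla u\|_{L^4(B_1)}\le C$.

This estimate holds, after rescaling, on every boundary ball. Combined with interior estimates, it gives
$$\Big(\frac1{|B|}\int_B|\nabla u|^4\Big)^{1/4}\le C\Big(\frac1{|8B|}\int_{8B}|\nabla u|^2\Big)^{1/2}$$
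for every ball with $8B\subset B_2$. By Gehring's lemma [Gi, Chapter V], there is $t=t(d,M)>4$ with
$$\|\nabla u\|_{L^t(B_1)}\le C.\tag{7}$$

*Step 2: decay in boundary strips.* We use a translation argument in the style of Savaré [Sa]. Choose $\chi\in C_c^\infty(B_{7/4})$ equal to $1$ on $B_{3/2}$. Put $w=\chi u$ and $g=[\Delta^2,\chi]u$. Then
$$\|w\|_{H^2(\mathbb R^d)}+\|g\|_{H^{-1}(\mathbb R^d)}\le C.$$
For $h>0$, the function $w_h=w(\cdot-he_d)$ belongs to $H_0^2(\{x_d>\varphi\})$ and has the same energy as $w$. Hence
$$\|\nabla^2(w-w_h)\|_2^2=2\int\Delta w\,\Delta(w-w_h)=2\langle g,w-w_h\rangle\le Ch .$$
On the strip $S_h=\{0<x_d-\varphi(x')<h\}$ we have $w_h=0$. Poincaré's inequality on vertical lines now gives
$$\int_{S_h\cap B_1}|\nabla u|^2\le h^2\int_{S_h}|\nabla^2w|^2\le Ch^3.\tag{8}$$

*Step 3: interpolation.* For $2<q<t$, estimates (7) and (8) give
$$\int_{S_h\cap B_1}|\nabla u|^q\le Ch^{3(t-q)/(t-2)}.$$
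The exponent exceeds $1$ when $q<(2t+2)/3$, and $(2t+2)/3>10/3$. Since $\delta\approx x_d-\varphi(x')$, summing over dyadic $h$ proves (6).

*Step 4: dimensions $8$ and $9$.* Here we sharpen the power-weight argument of Maz'ya and Shen. Put $a=(d-4)/2$ and $b=d/2$. Suppose $0<\sigma<a$ and
$$\sqrt{a^2-\sigma^2}+\sqrt{b^2-\sigma^2}>2\sigma.\tag{9}$$
We claim that for $v\in C_c^\infty(\mathbb R^d\setminus\{0\})$,
$$\int\Delta v\,\Delta(|x|^{-2\sigma}v)\ge c\int v^2|x|^{-2\sigma-4}.\tag{10}$$
Expand $|x|^{a-\sigma}v$ in spherical harmonics of degree $l$, and take the Fourier transform in $\log|x|$, with dual variable $\tau$. The left side of (10) has multiplier
$$\operatorname{Re}\big[((a+l)^2-(\sigma+i\tau)^2)((b+l)^2-(\sigma+i\tau)^2)\big]=(A_l+\tau^2)(B_l+\tau^2)-4\sigma^2\tau^2,$$
where $A_l=(a+l)^2-\sigma^2$ and $B_l=(b+l)^2-\sigma^2$. We have
$$(A_l+\tau^2)(B_l+\tau^2)\ge(\sqrt{A_l}+\sqrt{B_l})^2\tau^2 .$$
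By (9), the multiplier is therefore at least $cA_0B_0$. This proves (10).

Let $z\in\partial\Omega\cap B_{5/4}$. Exhaust $\Omega\cap B_2$ by relatively compact open subsets, and let $w_j$ be the $H_0^2$ solutions of $\Delta^2w_j=g$ in them. Then $w_j\to w$ in $H^2$. Test with $|x-z|^{-2\sigma}w_j$. Since $g$ is supported away from $z$, (10) and Fatou's lemma give
$$\int w^2|x-z|^{-2\sigma-4}\le C.$$
Interior estimates then give $|\nabla u|\le C\delta^{-(1+a-\sigma)}$ in $\Omega\cap B_1$. Together with (8), this proves (6) for
$$2<q<2+\frac{2}{1+a-\sigma}.$$
Condition (9) holds for $d=8$, $\sigma=39/20$, and for $d=9$, $\sigma=7/3$. The resulting upper limits are $82/21>3.9$ and $26/7>3.7$. ∎

## 4. Proof of Theorem 1

Write $I(P,r)=B(P,r)\cap\partial\Omega$. Let $\mathcal M$ be the uncentered maximal operator on $\partial\Omega$. Let $N$ be the nontangential maximal operator for the regions $\{x\in\Omega:|x-Q|<a_0\delta(x)\}$, with $a_0$ fixed and large. We use two known results.

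**The $L^2$ theory** [DKV1, V]. The problem $(D)_2$ is uniquely solvable. For $f\in C_c^\infty(\mathbb R^d)$, its solution also solves $(R)_2$, and so is the variational solution with $u-f\in H_0^2(\Omega)$. It satisfies
$$\|N(\nabla u)\|_{L^2(\partial\Omega)}\le C\big(\|\nabla f\|_{L^2(\partial\Omega)}+\|f\|_{L^2(\partial\Omega)}\big).$$

**The real-variable lemma** (Caffarelli–Peral, Shen [S2]; in this form, [AM, Theorem 3.1 and §5]). Let $2<p<q$, $0\le F\in L^2(\partial\Omega)$ and $g\in L^p(\partial\Omega)$. Suppose that on every surface ball $I$ of radius less than $r_0$ we have $F\le F_1+F_2$, where $F_1,F_2\ge0$ and
$$\frac1{|I|}\int_IF_1^2\le C\inf_I\mathcal M(g^2),\qquad\Big(\frac1{|I|}\int_IF_2^q\Big)^{2/q}\le C\inf_I\mathcal M(F^2)+C\inf_I\mathcal M(g^2).$$
Then $\|F\|_p\le C'(\|F\|_2+\|g\|_p)$.

Let $u$ be the solution with smooth data $f$. Put $F=N(\nabla u)$ and $g=|\nabla f|$, and take $q$ from Proposition 6.

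Fix a small ball $I=I(P,r)$ and put $K=a_0+2$. Choose $\zeta\in C_c^\infty(B(P,4Kr))$ equal to $1$ on $B(P,3Kr)$, with $|\nabla\zeta|\le C/r$. Let $c$ be the mean of $f$ on $I(P,4Kr)$. Let $u_1$ be the solution with data $\zeta(f-c)$, and set
$$u_2=u-c-u_1,\qquad F_i=N(\nabla u_i).$$
The $L^2$ theory and Poincaré's inequality on the boundary give
$$\int_{\partial\Omega}F_1^2\le C\int_{I(P,Cr)}g^2 .$$
This is the first hypothesis of the lemma. It also shows that
$$S^2:=\sup_{\rho\ge r}\frac1{|I(P,\rho)|}\int_{I(P,\rho)}F_2^2\le C\inf_I\mathcal M(F^2)+C\inf_I\mathcal M(g^2).$$

Let $x$ lie in the approach region of a point $Q\in I$. Suppose first that $\delta(x)\ge r$. Then $|\nabla u_2(x)|\le F_2$ on a surface ball of radius $\delta(x)$ contained in $I(P,C\delta(x))$. Hence $|\nabla u_2(x)|\le CS$.

If instead $\delta(x)<r$, then $B(x,\delta(x)/2)\subset B(P,Kr)$, and interior estimates give
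$$|\nabla u_2(x)|^q\le C\int_{B(x,\delta(x)/2)}|\nabla u_2|^q\,\delta^{-d}.$$
A given point $y$ occurs in these integrals only for $Q$ in a set of measure at most $C\delta(y)^{d-1}$. Also, $u_2$ extended by zero is clamped in $B(P,2Kr)$. Fubini's theorem and (6) therefore give
$$\frac1{|I|}\int_IF_2^q\le CS^q+Cr^{1-d}\int_{\Omega\cap B(P,Kr)}\frac{|\nabla u_2|^q}\delta\le CS^q+C\Big(r^{-d}\int_{B(P,2Kr)}|\nabla u_2|^2\Big)^{q/2}.$$
The last integral is at most $Cr\int_{I(P,Cr)}F_2^2$, so the right side is at most $CS^q$. This is the second hypothesis.

For $2<p<q$ we conclude that
$$\|N(\nabla u)\|_p\le C(\|\nabla f\|_p+\|f\|_p).$$
Integration along nontangential paths gives the same bound for $N(u)$. Smooth data are dense by definition, so existence follows. Uniqueness follows from uniqueness for $(D)_2$.

The range $2-\varepsilon<p\le2$ is in [DKV1]. The statement about $(R)_p$ follows from the duality theorem of [KS]. ∎

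## 5. From one amplifying obstacle to a Lipschitz counterexample

Let $L$ be either operator in Theorem 3, acting in $\mathbb R^n$ with $n>2m$. Let $H$ be the completion of complex-valued $C_c^\infty$ in the energy norm $\|v\|=\langle Lv,v\rangle^{1/2}$, which is equivalent to $\|\nabla^mv\|_2$.

For a closed set $E$, let $V(E)$ be the closure of $C_c^\infty(\mathbb R^n\setminus E)$ in $H$. Let $\Pi_E$ be the orthogonal projection onto $V(E)^\perp$. Elements of $V(E)^\perp$ solve $Lw=0$ off $E$. Multiplication by $\chi\in C_c^\infty$ is bounded on $H$, so
$$v\in V(E),\quad E'\cap\operatorname{supp}\chi\subset E\quad\Longrightarrow\quad\chi v\in V(E').\tag{11}$$

For compact $E$ and $v\in H^m_{\rm loc}$, put $\Pi_Ev=\Pi_E(\zeta v)$, where $\zeta\in C_c^\infty$ equals $1$ near $E$. This does not depend on $\zeta$. If $0\notin E$, define, for constant $c$,
$$A_Ec=c-(\Pi_Ec)(0).$$
This is the value at the origin of the solution that is clamped on $E$ and tends to $c$ at infinity. Thus $A_E$ is a real number for $\Delta^2$, and a real matrix for the Lamé system.

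**Proposition 7.** Suppose $\|A_E\|>1$ for some compact $E\subset\mathbb R^n\setminus\{0\}$. Then there are a bounded Lipschitz domain $\Omega\subset\mathbb R^{n+1}$ and a real $f\in C_c^\infty(\Omega)$ whose solution lies outside $L^p(\Omega)$ for all large $p$.

*Proof.* *Step 1: a self-similar solution in $\mathbb R^n$.* In the Lamé case, polar decomposition gives $R\in O(n)$ such that $R^{-1}A_E$ has the eigenvalue $\Lambda_0=\|A_E\|$. In the scalar case, let $R$ be the identity and $\Lambda_0=A_E$.

For small $s\in(0,\frac12)$, define
$$Sw(x)=R\,w(s^{-1}R^{-1}x).$$
This map preserves solutions, and $\|Sw\|=s^{(n-2m)/2}\|w\|$. For $w\in W=V(E)^\perp$ and $\Lambda$ near $\Lambda_0$, set
$$g=\sum_{k\in\mathbb Z}\Lambda^kS^kw,\qquad M_s(\Lambda)w=\Pi_Eg .$$
The terms with $k\ge1$ have total norm $O(s^{(n-2m)/2}\|w\|)$. Since $w$ is a solution near $0$,
$$S^{-j}w=R^{-j}w(0)+O(s^j\|w\|)$$
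in $C^m$ on any fixed ball, once $s^j$ is small. As $|\Lambda|>1$, the series converges in $H^m_{\rm loc}$.

These estimates also show that, as $s\to0$, the analytic family $M_s(\Lambda):W\to W$ converges in norm, uniformly near $\Lambda_0$, to
$$M_0(\Lambda)w=w+\Pi_E\big[(\Lambda R-I)^{-1}w(0)\big].$$
This is the identity plus an operator of finite rank. It is invertible exactly when
$$I+(\Lambda R-I)^{-1}(I-A_E)=(\Lambda R-I)^{-1}(\Lambda R-A_E)$$
is invertible. So on a small closed disc centered at $\Lambda_0$ and contained in $\{|\Lambda|>1\}$, it is singular only at the center.

For small $s$, the operator $M_s(\Lambda)$ must be singular somewhere in this disc. Otherwise, along a sequence $s\to0$, the inverses would be uniformly bounded on the boundary circle. By the maximum principle they would be bounded at $\Lambda_0$, contradicting $\ker M_0(\Lambda_0)\ne0$.

Fix such $s$ and $\Lambda$. For small $s$ the operator $M_s(\Lambda)$ is Fredholm of index zero, so there is $w\neq0$ with $\Pi_Eg=0$. Put
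$$Z=\{0\}\cup\bigcup_{k\in\mathbb Z}(sR)^kE.$$
The copies of $E$ lie in disjoint annuli. We have $S^{-1}g=\Lambda g$, and $Lg=0$ off $Z$. Also $g\ne0$, because $Lg=Lw\neq0$ near $E$.

Finally, $\chi g\in V(Z)$ for every $\chi\in C_c^\infty$. If $\chi$ vanishes near $0$, this follows from $\Pi_Eg=0$, self-similarity, (11) and a partition of unity. The general case follows because, for a radial cutoff $\eta$,
$$\|\eta(s^{-k}\cdot)g\|=\|\Lambda^kS^k(\eta g)\|\to0.$$

*Step 2: a compact transfer operator.* Now work in $\mathbb R^d$, $d=n+1$, with the same notation and with $Re_d=e_d$. Extend $g$ independently of $x_d$, giving it last component zero in the Lamé case. Let $B$ be the unit ball.

Let $K$ be closed with $sRK=K$. Call $v\in H^m(B)$ a *$K$-solution* if $Lv=0$ in $B\setminus K$ and $\chi v\in V(K)$ for all $\chi\in C_c^\infty(B)$. Then $g$ is a nonzero $K_\infty$-solution, where $K_\infty=Z\times\mathbb R$.

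Fix $\chi\in C_c^\infty(B)$ equal to $1$ near $\overline{B_{1/2}}$. Define an operator on $H^m(B)$ by
$$T_Kv=\Big(S^{-1}(I-\Pi_K)L^{-1}[L,\chi]v\Big)\Big|_B,$$
where $L^{-1}:H^*\to H$ is the inverse on the whole space. It has three properties.

1. The commutator has order $2m-1$, so $[L,\chi]:H^m(B)\to H^*$ is compact. Hence $T_K$ is compact, and strong convergence of the projections $\Pi_K$ implies norm convergence of the operators $T_K$.
2. Every $T_Kv$ is a $K$-solution, because $[L,\chi]v$ vanishes on $B_{1/2}$.
3. If $v$ is a $K$-solution, then $(I-\Pi_K)L^{-1}[L,\chi]v=\chi v$. Hence $T_Kv=S^{-1}v$ on $B$.

In particular, $\Lambda$ is an eigenvalue of $T_{K_\infty}$.

*Step 3: Lipschitz approximation.* For $a,b>0$ consider the $sR$-invariant sets
$$K_{a,b}=\{x_d\le a|x'|-b\operatorname{dist}(x',Z)\},\qquad K_a=\{x'\in Z,\ x_d\le a|x'|\}.$$
As $b\to\infty$, the sets $K_{a,b}$ decrease to $K_a$. A compact set disjoint from $K_a$ is eventually disjoint from $K_{a,b}$. So the spaces $V(K_{a,b})$ increase and have dense union in $V(K_a)$.

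As $a\to\infty$, the spaces $V(K_a)$ decrease to $V(K_\infty)$. Indeed, let $v$ lie in all of them. By (11), $\psi v\in V(K_\infty)$ for every $\psi\in C_c^\infty(\{x'\neq0\})$. Such products approximate $v$ in $H$, by Hardy's inequalities
$$\big\||x'|^{j-m}\nabla^jv\big\|_2\le C\|v\|,\qquad 0\le j<m,$$
which hold because $n>2m$.

The projections therefore converge strongly in both limits. Nonzero eigenvalues of compact operators are stable under small norm perturbations. Choosing first $a$ and then $b$ large, we obtain a Lipschitz subgraph $K=K_{a,b}$ for which $T_K$ has an eigenvalue $\Lambda'$ with $|\Lambda'|>1$.

*Step 4: smooth data.* Let
$$\Omega=\{|x'|<2,\ x_d<2a+2\}\setminus K.$$
This is a bounded Lipschitz domain with $\Omega\cap B=B\setminus K$. Write $u_f\in H_0^m(\Omega)$ for the solution with right side $f$.

Choose a nonzero continuous functional $\ell$ on $H^m(B)$ with $\ell\circ T_K=\Lambda'\ell$. By property 2, there is a $K$-solution $v$ with $\ell(v)\neq0$. For $f_0=[L,\chi]v$ we have $u_{f_0}=\chi v$, and so
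$$\ell(S^{-1}u_{f_0})=\Lambda'\ell(v)\ne0.$$
Approximate $f_0$ in $H^{-m}(\Omega)$ by functions in $C_c^\infty(\Omega\setminus\overline{B_{1/2}})$, and take a real or imaginary part. This gives a real $f$ in that class with $\ell(S^{-1}u_f)\neq0$.

The function $S^{-1}u_f$ is a $K$-solution. By property 3, $\|S^{-k}u_f\|_{H^m(B)}\ge c|\Lambda'|^k$ for all $k\ge1$. Caccioppoli's inequality $\|v\|_{H^m(B_{1/2})}\le C\|v\|_{L^2(B)}$ for $K$-solutions then yields
$$\Big(s^{-kd}\int_{B_{s^k}}|u_f|^2\Big)^{1/2}\ge c|\Lambda'|^k .$$
Thus $u_f\notin L^p(\Omega)$ whenever $s^{-d/p}<|\Lambda'|$. ∎

## 6. Amplifying obstacles

### The biharmonic operator

**Lemma 8.** Let $n\ge5$, and let $t_1=0,t_2,\dots$ be dense in $(-1,1)$. Put
$$E_j=S^{n-1}\cap\{x_n\in\{t_1,\dots,t_j\}\}.$$
For $L=\Delta^2$ we have $A_{E_j}\to1-n/4$.

*Proof.* Define
$$U(x)=\begin{cases}\frac n4-\frac{n-4}4|x|^2,&|x|\le1,\\[2pt] \frac n4|x|^{4-n}-\frac{n-4}4|x|^{2-n},&|x|\ge1.\end{cases}$$
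Then $U\in C^2\cap H$, $U=1$ on the unit sphere, and $\Delta^2U$ is a multiple of surface measure on the sphere. So $U$ is orthogonal to every element of $H$ with zero trace on the sphere.

The trace of an $H^2$ function on the latitude $S^{n-1}\cap\{x_n=t\}$ depends continuously on $t$, in $L^2$. Hence elements of $\bigcap_jV(E_j)$ have zero trace on the sphere. It follows that $\Pi_{E_j}U\to U$ in $H$.

We next show that $\Pi_{E_j}1=\Pi_{E_j}U$. Let $\zeta$ be a cutoff equal to $1$ near the sphere, and put $v=\zeta-U$ and $\rho=\operatorname{dist}(\cdot,E_j)$. Then $v\in C^2$ and $|v|\le C\rho$. Let $\eta_\epsilon$ be a logarithmic cutoff equal to $1$ for $\rho\le\epsilon^2$ and to $0$ for $\rho\ge\epsilon$. Since $E_j$ has codimension two,
$$\|\nabla^2(\eta_\epsilon v)\|_2^2\le C\epsilon^2+\frac C{|\log\epsilon|^2}\int_{\epsilon^2}^{\epsilon}\frac{d\rho}\rho\to0 .$$
Thus $v\in V(E_j)$, as required.

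All the functions $\Pi_{E_j}1$ are biharmonic in the unit ball, so $(\Pi_{E_j}1)(0)\to U(0)=n/4$. ∎

For $n\ge9$ we have $|1-n/4|>1$. Proposition 7 now proves **Theorem 3(a)**.

### The Lamé system

Put $\tau=\kappa/(2+\kappa)>0$, and let $\Phi$ be the Newtonian kernel. The Kelvin matrix is
$$\Gamma(x)=\frac{\Phi(x)}{1+\tau}\Big(I+\tau(n-2)\frac{x\otimes x}{|x|^2}\Big).$$
Let $D$ be the closed unit disc in $\{x_n=0\}$, and put $w_c=\Pi_Dc$. Define the capacity matrix by $c'\cdot\mathcal Cc=\langle Lw_c,w_{c'}\rangle$. By symmetry, $\mathcal C=\operatorname{diag}(\alpha,\dots,\alpha,\beta)$.

Let $\phi$, $\nu$ and $\gamma>0$ be the Newtonian equilibrium potential, equilibrium measure and capacity of $D$. Using $\phi e_1$ as a competitor for $w_{e_1}$ gives
$$\alpha\le\gamma+\kappa\int(\partial_1\phi)^2\le\gamma\Big(1+\frac\kappa{n-1}\Big).$$
For $x,y\in D$ we have $\Gamma_{nn}(x-y)=\Phi(x-y)/(1+\tau)$. The Cauchy–Schwarz inequality in the energy space therefore gives
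$$\gamma^2=\langle\nu e_n,w_{e_n}\rangle^2\le\beta\iint\Gamma_{nn}(x-y)\,d\nu\,d\nu=\frac{\beta\gamma}{1+\tau}.$$
Hence $\beta/\alpha\ge1+\tau/2$ for large $n$.

Take $c=e_1+e_n$. The angle $\theta$ between $c$ and $\mathcal Cc$ is then bounded below by a positive number depending only on $\kappa$. Let $y$ be the unit vector parallel to $c/|c|-\mathcal Cc/|\mathcal Cc|$. Then $c\cdot\Gamma(y)\mathcal Cc$ is a positive multiple of
$$\cos\theta-\tfrac12\tau(n-2)(1-\cos\theta),$$
which is negative for large $n$.

The distribution $Lw_c$ is supported in $D$ and has total mass $\mathcal Cc$. Hence
$$w_c(x)=\Gamma(x)\mathcal Cc+O(|x|^{1-n}).$$
For $x_0$ far out in the direction $y$, we get $c\cdot w_c(x_0)<0$, and so $|c-w_c(x_0)|>|c|$. The set $E=D-x_0$ therefore has $\|A_E\|>1$. Proposition 7 gives the domain and the solution $u$ in **Theorem 3(b)**.

For the last assertion of that theorem, put $h=\Gamma*f-u$, using the Kelvin matrix of $\mathbb R^d$. This is the variational solution of $Lh=0$ with smooth boundary data. By the $L^2$ Dirichlet and regularity theory [DKV2, Ga], it is the unique solution with these data and $N(h)\in L^2$. For large $p$ we have $h\notin L^p(\Omega)$, so $N(h)\notin L^p(\partial\Omega)$. ∎

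## 7. Proof of Theorem 4

We first compute the effect of one small obstacle. Let $G\ni0$ be a bounded open subset of $\mathbb R^d$, and let $v\in H_0^2(G)$ be biharmonic near $0$. Let $E$ be one of the sets in Lemma 8, with $n=d$. Let $v_s$ be the orthogonal projection of $v$ onto $H_0^2(G\setminus sE)$. We claim that, as $s\to0$,
$$\|v_s-v\|\to0,\qquad v_s(0)\to A_E\,v(0).\tag{12}$$

Put $y_s=\Pi_E(v(s\,\cdot))$. Then $y_s\to y=v(0)\Pi_E1$ in $H$. The function $z_s=(v-v_s)(s\,\cdot)$ has least energy among all $z\in H_0^2(s^{-1}G)$ with $\Pi_Ez=y_s$. Comparison with cutoffs of $y_s$ at a large radius gives $\limsup\|z_s\|\le\|y\|$. Hence
$$\|z_s-y_s\|^2=\|z_s\|^2-\|y_s\|^2\to0.$$
So $z_s\to y$ in $H$, and also at the origin by interior estimates. Since $\|v-v_s\|=s^{(d-4)/2}\|z_s\|$, this proves (12).

Now let $d\ge8$. By Lemma 8, for every $\eta>0$ we can choose $E$ with $|A_E|>1-\eta$.

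Start with $\Omega_0=B_1$, a function $u_0\in C_c^\infty(B_1)$ equal to $1$ near $0$, and $f=\Delta^2u_0$. Suppose we have constructed $\Omega_j\ni0$ and its solution $u_j$, with $|u_j(0)|>1/2$. Choose $x_j\ne0$ such that
$$|x_j|<2^{-j},\qquad B(0,2|x_j|)\subset\Omega_j\setminus\operatorname{supp}f,\qquad |u_j(x_j)|>1/2.$$
By (12) and interior estimates, we can choose $E^{(j)}$ and $s_j<|x_j|/4$ so that the solution $u_{j+1}$ in $\Omega_{j+1}=\Omega_j\setminus s_jE^{(j)}$ satisfies
$$\|u_{j+1}-u_j\|\le2^{-j},\qquad|u_{j+1}(0)|\ge(1-2^{-j-2})|u_j(0)|,$$
and $|u_{j+1}(x_i)-u_j(x_i)|\le2^{-j-3}$ for all $i\le j$. The induction continues because $\prod_{j\ge0}(1-2^{-j-2})>1/2$.

The set $\Omega=\bigcap_j\Omega_j\setminus\{0\}$ is open. It is connected because the removed spheres have codimension two. The functions $u_j$ converge in $H$ to some $u$. By (11) and a cutoff at the origin, $u\in H_0^2(\Omega)$. Also $\Delta^2u=f$ in $\Omega$, and $|u(x_i)|\ge1/4$ for every $i$.

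Each $E^{(j)}$ contains the equator, which has positive $H^2$-capacity. By scaling, each of the disjoint intervals $(s_j,2s_j)$ contributes at least a fixed positive amount to the Wiener integral. The integral therefore diverges. ∎
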